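\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fH}{{\mathfrak H}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\bh}{{\mathbf h}}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\tK}{{\widetilde K}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Aut}{{\rm Aut}}
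\newcommand{\cores}{{\rm cor}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\dR}{{\rm dR}}
\newcommand{\half}{{\tfrac12}}

\title[Hodge structures of Hilbert modular varieties]
{On the rational Hodge structure and the periods of local systems over Hilbert modular varieties via theta kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Hilbert modular variety for $PGL_2$ over a totally real field of degree $n$, of arbitrary level, and $\V$ an irreducible automorphic local system over $X$. We prove that the rational Hodge structure cut out of $H^n(X,\V)$ by a cuspidal eigenform is a tensor product of Hodge structures of rank two. The same factors give its contribution to the Shimura variety of every quaternion algebra ramified at a real place. Whenever the form occurs on a Shimura curve, in particular whenever $n$ is odd, we prove the corresponding period relation over the Hecke field. This gives Deligne's conjecture for these forms in all weights.
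\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real field of degree $n\geq2$ and discriminant $d_F$, and $\Sigma$ its set of real embeddings. The irreducible automorphic local systems $\V_m$ on a Hilbert modular variety $X$ of $F$ are indexed by $m\in\Z_{\geq0}^\Sigma$. Extending the work of Matsushima and Shimura \cite{MS} on compact quotients, M\"uller-Stach, Sheng, Ye and Zuo \cite[Theorems 1.1, 1.5]{MSYZ} determined $H^*(X,\V_m)$, for $m\neq0$, as a real mixed Hodge structure. All of it is of Hodge--Tate type except for a pure summand of $H^n$. The Hodge numbers of that summand are sums, over subsets of $\Sigma$, of dimensions of spaces of cusp forms.

A pure real Hodge structure is determined by its Hodge numbers, but a rational one also has periods. In this paper we determine the rational structure, in the form conjectured by Oda \cite{Od1,Od2}. We work with the adjoint group, so that $m_\sigma=2j_\sigma$ is even. We allow $m=0$, and we twist $\V_m$ to have weight zero.

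For a quaternion algebra $B$ over $F$ let $\delta(B)\subset\Sigma$ be the set of split real places, $G_B=B^\times/F^\times$, and
$$X_B=G_B(F)\backslash(\C-\R)^{\delta(B)}\times G_B(\A_f)$$
the tower of Shimura varieties. For $B=M_2(F)$ these are the Hilbert modular varieties. Let $\pi$ be a cuspidal representation of $PGL_2(\A)$ of weight $m$; this means that $\pi_\sigma$ is the discrete series of weight $m_\sigma+2$. Let $E$ be its field of rationality, a totally real field. If $\pi$ transfers to $G_B$, the finite part $\Pi_B$ of the transfer is defined over $E$, and
$$H(B,\pi)=\Hom_{G_B(\A_f)}\bigl(\Pi_B,H^{|\delta(B)|}(X_B,\V_m)\bigr)$$
is an $E$-Hodge structure, that is, a $\Q$-Hodge structure with an action of $E$.

\begin{theorem}\label{thm1}
For every $\pi$ there are $E$-Hodge structures $H_\sigma(\pi)$, $\sigma\in\Sigma$, of rank two and of type $\{(j_\sigma+1,-j_\sigma),(-j_\sigma,j_\sigma+1)\}$ at the given embedding of $E$, such that:
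\begin{itemize}
\item[(i)] $H(M_2(F),\pi)\cong\bigotimes_{\sigma\in\Sigma}H_\sigma(\pi)$.
\item[(ii)] $H(B,\pi)\cong\bigotimes_{\sigma\in\delta(B)}H_\sigma(\pi)$ for every $B$ which is ramified at some real place and to which $\pi$ transfers.
\end{itemize}
\end{theorem}

For $m\neq0$ the pure summand of $H^n(X,\V_m)$ is a sum of copies of the $H(M_2(F),\pi)$, and Hecke operators split off the Hodge--Tate part over a number field \cite{Ha}. So Theorem \ref{thm1} completes the description in \cite{MSYZ} for these varieties. Expanding the tensor product gives back the sum over subsets of $\Sigma$.

Our second result concerns the algebraic structure on the holomorphic forms. The representation $\pi$ occurs on a Shimura curve if and only if
\begin{equation}\label{H}
n\text{ is odd, or }\pi\text{ is square-integrable at some finite place }v_0.
\end{equation}
In that case let $B_\sigma$ be the algebra with $\delta(B_\sigma)=\{\sigma\}$ whose finite ramification is empty for odd $n$ and $\{v_0\}$ for even $n$. The $X_{B_\sigma}$ are the complex fibres of one tower of curves over $F$. The $H(B_\sigma,\pi)$ are the Betti realizations of a motive over $F$ with $L$-function $L(s-\half,\pi)$ \cite{Ca}. A generator of $F^1$ of its de Rham realization has periods $c_\sigma^\pm\in(E\otimes\C)^\times$. On the other hand, the Hilbert newform has Shimura's periods $p^\epsilon\in(E\otimes\C)^\times$, $\epsilon\in\{\pm\}^\Sigma$. See \S\ref{prelim} for the definitions.

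\begin{theorem}\label{thm2}
Let $\pi$ be of any weight and assume \eqref{H}. Then:
\begin{itemize}
\item[(i)] $\sqrt{d_F}\;p^\epsilon\in E^\times\prod_\sigma c_\sigma^{\epsilon_\sigma}$ for every $\epsilon$.
\item[(ii)] Deligne's conjecture \cite{De1} holds for this motive. More precisely, let $\xi$ be a Hecke character of finite order with Gauss sum $G(\xi)$, let $l$ be an integer with $|l|\leq\min j_\sigma$, and put $\epsilon_\sigma=(-1)^l\xi_\sigma(-1)$. Then
$$\frac{\sqrt{d_F}\;L(\half+l,\pi\otimes\xi)}{(2\pi i)^{nl}\,G(\xi)\prod_\sigma c_\sigma^{\epsilon_\sigma}}$$
is algebraic and $\Aut(\C)$-equivariant in $(\pi,\xi)$.
\end{itemize}
\end{theorem}

For $m=0$ and $E=\Q$, Faltings' isogeny theorem turns this into the rationality predicted by the conjecture of Birch and Swinnerton-Dyer. For example:

\begin{corollary}
Let $A$ be any modular elliptic curve over a totally real field $F$ of odd degree, and $\omega\neq0$ an invariant differential over $F$. Then
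$$\sqrt{d_F}\;L(A,1)\in\Q\cdot\prod_\sigma\int_{A_\sigma(\R)}|\omega|.$$
\end{corollary}

For surfaces and weight two, the factorization in Theorem \ref{thm1}, (i) is due to Oda \cite{Od1}. Factorizations of periods up to algebraic numbers were conjectured by Shimura \cite{Sh2} and largely proved by him, Harris \cite{Hr} and Yoshida \cite{Yo}; see also Hida \cite{Hi}. The closest work is that of Guitart and Molina \cite{GM}, for $\pi$ attached to an elliptic curve of non-square conductor. They prove Theorem \ref{thm1}, (i). Under \eqref{H} they identify the factors with the cohomology of the curve, and obtain (ii) up to square roots of rational numbers. They note that the proof of the exact statement in \cite{Od2} appears incomplete. Ichino and Prasanna \cite{IP2} compare two algebras with the same set $\delta(B)$, by Hodge classes which are also Tate classes. For CM motives Deligne's conjecture is a theorem of Blasius \cite{Bl}, which we use.

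Our method is to restrict Siegel theta functions and their derivatives to a Shimura subvariety of Mumford's type \cite{Mu1}. The resulting differential form is algebraic because of the moduli interpretation. Its Betti periods are computed by the Siegel--Weil formula and an unfolding like the one in \cite{DPV}. For a product of three algebras over $F$, the underlying theta correspondence is the one used in \cite{IP1} to compare Petersson norms. We also need a form twisted by a quadratic extension. It removes the root number obstructions, and is the reason why no local hypothesis occurs in Theorem \ref{thm1}, or in Theorem \ref{thm2} for odd $n$.

We do not treat non-trivial central characters (hence odd $m_\sigma$) or totally indefinite division algebras. Nor do we show that the isomorphisms of Theorem \ref{thm1} are absolute Hodge.

Section \ref{prelim} fixes notation and states the results we quote. Section \ref{kernels} constructs the theta kernels. Their de Rham and Betti rationality are proved in sections \ref{derham} and \ref{betti}. The last section compares the two and proves the theorems.

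\section{Preliminaries and two actions of $\Aut(\C)$}\label{prelim}

Throughout, $\tau$ denotes an automorphism of $\C$ and $\fH$ the upper half plane. Let $\psi$ be the standard character of $\A/F$, and define $u_\tau\in\hat\Z^\times$ by $\tau\psi(x)=\psi(u_\tau x)$ on $\A_f$. Our $L$-functions have centre $\half$ and no gamma factors. Haar measures on finite adelic groups give rational volume to compact open subgroups, and integrals over towers are normalized by them. We write $[H]=H(F)\backslash H(\A)$, and $\eta_K$ for the character of a quadratic extension $K$.

Let $\fb_\sigma$ be the trace zero part of $B\otimes_{F,\sigma}\C$, with the form $(x,y)=\half{\rm tr}(xy)$. Let $\mathcal H^j(\fb_\sigma)\subset{\rm Sym}^j\fb_\sigma$ be the span of the $e^j$ with $e$ nilpotent, with the form $(e^j,e'^j)=(e,e')^j$. Then $\V_m$ is attached to $V_m=\bigotimes_\sigma\mathcal H^{j_\sigma}(\fb_\sigma)$. For $\sigma\in\delta(B)$, the line $F^1\fb_\sigma$ at $z$ is spanned by $n_z=\left(\begin{smallmatrix}z&-z^2\\1&-z\end{smallmatrix}\right)$. An element $\alpha\in B$ of trace zero gives a vector $v_\alpha\in V_m$, defined in each factor by $(v_\alpha,e^j)=(\alpha,e)^j$. This is a zonal harmonic, and in each factor
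\begin{equation}\label{zonal}
(v_\alpha,v_\alpha)=\kappa_j\,(\alpha,\alpha)^j,\qquad\kappa_j=j!/(2j-1)!!.
\end{equation}
Acting on scalars, $\tau$ maps $V_m$ to $V_{\tau m}$ and $v_\alpha$ to $v_\alpha$.

Let $S_B(\pi)\cong\Pi_B$ be the $\pi$-part of the space of holomorphic forms of top degree on $X_B$ with values in the last step of the Hodge filtration. Let $\iota_\sigma$ be the involution of $X_B$ which conjugates $z_\sigma$. The $\pi$-part of the cohomology is the direct sum of the translates of $S_B(\pi)$ by the group generated by the $\iota_\sigma$. The space $S_B(\pi)$ has Hodge type $\sum_{\sigma\in\delta(B)}(j_\sigma+1,-j_\sigma)$, and $\iota_\sigma$ reverses the summand indexed by $\sigma$ \cite{MS,Ha,MSYZ}.

For $\epsilon\in\{\pm\}^{\delta(B)}$ let $[\omega]^\epsilon$ be the projection of the class of $\omega$ to the $\epsilon$-eigenspace of the $\iota_\sigma$. For $\omega,\omega'\in S_B(\pi)$, consideration of types gives
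\begin{equation}\label{riemann}
\int_{X_B}(\omega,\bar\omega')=2^{|\delta(B)|}\int_{X_B}([\omega]^\epsilon,[\bar\omega']^{-\epsilon}).
\end{equation}
The map $\omega\mapsto[\omega]^\epsilon$ identifies $S_B(\pi)$ with the $\epsilon$-eigenspace of the $\pi$-part. So the action of $\tau$ on Betti cohomology induces semilinear maps
$$\tau^\epsilon:S_B(\pi)\to S_B(\tau\pi).$$

We consider all conjugates of $\pi$ simultaneously. A number depending on $\pi$ is then an element of $E\otimes\C$. It is fixed by $\Aut(\C/k)$ if and only if it lies in $E\otimes k$. We write $a\sim_kb$ for $a/b\in(E\otimes k)^\times$, and omit $k$ if $k=\Q$. The lines $\Hom_{G_B(\A_f)}(\Pi_B,S_B(\pi))$ form a free $E\otimes\C$-module $\sM_B$ of rank one. It has a generator $\bb_B^\epsilon$ fixed by all $\tau^\epsilon$.

\begin{lemma}\label{criterion}
Suppose $\epsilon_\sigma=+$, and let $\epsilon'$ differ from $\epsilon$ only at $\sigma$. Then $t(B,\sigma,\epsilon)=\bb_B^\epsilon/\bb_B^{\epsilon'}$ is purely imaginary. If $t(B,\sigma,\epsilon)\sim t_\sigma$ for all $\sigma$ and $\epsilon$, then $H(B,\pi)\cong\bigotimes_{\sigma\in\delta(B)}H_\sigma$. Here $H_\sigma=Ee_+\oplus Ee_-$, with $e_++t_\sigma e_-$ of type $(j_\sigma+1,-j_\sigma)$.
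\end{lemma}

\begin{proof}
The form $\omega^*=\overline{(\prod\iota_\sigma)^*\omega}$ lies in $S_B(\pi)$, and $[\omega^*]^\epsilon=(\prod\epsilon_\sigma)\overline{[\omega]^\epsilon}$. Hence $\tau^\epsilon=-\tau^{\epsilon'}$ when $\tau$ is complex conjugation, which gives the first claim. The classes $e_\epsilon=[\bb_B^\epsilon]^\epsilon$ form an $E$-basis of $H(B,\pi)$. After rescaling them by $E^\times$, the class of $\bb_B^+$ is $\sum_\epsilon(\prod_{\epsilon_\sigma=-}t_\sigma)e_\epsilon$. The map $e_\epsilon\mapsto\bigotimes e_{\epsilon_\sigma}$ sends this class to $\bigotimes(e_++t_\sigma e_-)$ and commutes with the $\iota_\sigma$. So it preserves the Hodge decomposition.
\end{proof}

We turn to the algebraic structure, for division algebras. For all algebras with the same finite ramification we identify the $B\otimes\A_f$ once and for all, and use the same model $\Pi_B$. Let $\tau B$ have the same finite ramification as $B$, and $\delta(\tau B)=\tau\delta(B)$. By the conjugation theorem \cite{DN}, \cite[Ch.~II, III]{Mi}, there is a $G_B(\A_f)$-equivariant isomorphism $\tau X_B\cong X_{\tau B}$. It is covered by equivariant isomorphisms of flat Lie algebra bundles $\tau\fb_\sigma\cong\fb_{\tau\sigma}$. We obtain semilinear maps
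$$\tau_\dR:S_B(\pi)\to S_{\tau B}(\tau\pi).$$

\begin{lemma}\label{unique}
These isomorphisms are unique, and so are those for a product of such towers. In particular $\tau_\dR=\tau^+$ if $\tau$ is complex conjugation or if $B$ is totally definite.
\end{lemma}

\begin{proof}
Let $G$ be the group in question. An equivariant automorphism of the tower has the form $[z,h]\mapsto[\varphi(z),gh]$ with $gG(F)^+g^{-1}\subset G(F)$. In each factor, $G(F)^+$ spans the endomorphisms of the Lie algebra, so $g\in G(F)$ by Skolem--Noether. We may thus take $g=1$. Then $\varphi$ commutes with the dense group $G(F)^+$ and is trivial. An equivariant horizontal automorphism of $\fb_\sigma$ commutes with $G(F)^+$ too, and is trivial. In the two special cases the isomorphisms are therefore the obvious ones.
\end{proof}

Under \eqref{H}, a generator over $E\otimes F$ of $F^1$ of the de Rham realization is a family of generators $w_\sigma\in\sM_{B_\sigma}$ with $\tau_\dR w_\sigma=w_{\tau\sigma}$. We put $c_\sigma^\pm=w_\sigma/\bb^\pm_{B_\sigma}$. By Lemma \ref{unique}, $c_\sigma^+$ is real. Deligne's period for the central value is $\prod_\sigma c_\sigma^+/\sqrt{d_F}$, the discriminant coming from restriction of scalars to $\Q$.

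We shall use the following three theorems.

\begin{theorem}[Shimura \cite{Sh1}; see also \cite{Hi,RT}]\label{shimura}
There is a generator $f$ of $\sM_{M_2(F)}$ such that the periods $p^\epsilon=f/\bb^\epsilon_{M_2(F)}$ have the following properties: $p^+$ is real, and for $\xi,l,\epsilon$ as in Theorem \ref{thm2}, (ii), the number
$$L(\half+l,\pi\otimes\xi)\big/\bigl((2\pi i)^{nl}G(\xi)p^\epsilon\bigr)$$
is $\Aut(\C)$-equivariant in $(\pi,\xi)$.
\end{theorem}

\begin{theorem}[Tunnell, Saito, Waldspurger \cite{Wa1,Wa2}, {\cite[\S1.4]{YZZ}}]\label{waldspurger}
Let $K/F$ be quadratic, $T=K^\times/F^\times$, and $\mu$ a character of $[T]$.
\begin{itemize}
\item[(i)] Exactly one of $\pi_v$ and its transfer to the division algebra has a non-zero $(T(F_v),\mu_v^{-1})$-equivariant functional, and this is unique up to a scalar. It is $\pi_v$ if $K_v$ is split or $\pi_v$ is a principal series. For $\mu_v=1$, it is $\pi_v$ if and only if $\varepsilon(\pi_v)\varepsilon(\pi_v\otimes\eta_{K,v})\eta_{K,v}(-1)=1$. If $\pi_v$ is square-integrable, this sign is $-1$ for some $K_v$.
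\item[(ii)] For $K\subset B$, the integral against $\mu$ over $[T]$ is non-zero on the transfer of $\pi$ to $G_B$ if and only if the local functionals exist and $L(\half,\pi_K\otimes\mu)\neq0$.
\end{itemize}
\end{theorem}

\begin{theorem}[Friedberg--Hoffstein \cite{FH}]\label{FH}
Let $\rho$ be a unitary cuspidal representation of $GL_2(\A)$. Consider the quadratic characters $\xi$ with prescribed components at finitely many places. If $\rho$ is self-dual, assume that $\rho\otimes\xi$ has root number $1$ for one of them. Then $L(\half,\rho\otimes\xi)\neq0$ for infinitely many of them.
\end{theorem}

\section{Theta kernels on products of quaternionic Shimura varieties}\label{kernels}

\begin{definition}\label{datum}
A \emph{datum} $\sD=(F',B',B,\chi)$ over $F$ consists of a totally real \'etale quadratic $F$-algebra $F'$ with character $\eta$, quaternion algebras $B'$ over $F'$ and $B$ over $F$, and a totally even Hecke character $\chi$ of $F$ with $\chi^2=\eta$. We require:
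\begin{itemize}
\item[(i)] $B$ is split at all finite places, and every simple factor of $B'\times B$ is ramified at some real place.
\item[(ii)] Of the three real places of $F'\times F$ above any $\sigma\in\Sigma$, exactly one is split in $B'\times B$.
\item[(iii)] Either $\sD$ is \emph{split}: $F'=F\times F$, $\chi=1$, and $B'=B_1\times B_2$, where $B_1$ and $B_2$ have the same finite ramification. Or $\sD$ is \emph{twisted}: $F'$ is a field and $B'$ is split at all finite places.
\end{itemize}
\end{definition}

Put $G=G_{B'}\times G_B$ and $Y=X_{B'}\times X_B$. This is a tower of projective varieties whose coordinates are indexed by $\Sigma$. Put $\tau\sD=(F',\tau B',\tau B,\tau\chi)$.

Let $\cores(B')$ be the corestriction to $F$, equal to $B_1\otimes B_2$ in the split case, with its multiplicative map $\cores:B'\to\cores(B')$. The local invariants show that $\cores(B')\otimes B\cong M_8(F)$. The simple module $M$ of this algebra carries a symplectic form adjoint to the product of the canonical involutions. The group $B'^\times\times B^\times$ acts by similitudes, with multiplier $\nu$ the product of the norms to $F$. On $G$ the multiplier is defined modulo squares, and we write $G^0$ for its kernel. At a real place $M_\sigma=\mathbb H\otimes\R^2$, with $\mathbb H$ the Hamilton quaternions, and $G^0(F_\sigma)=G(F_\sigma)^+$. We choose the signs of the form so that the points of $\fH^n$ give positive complex structures on $M\otimes\R$.

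We recall Waldspurger's extended Weil representation \cite{Wa1}, \cite[\S2.1]{YZZ}. Let $K_v$ be $F_v$ or an \'etale quadratic $F_v$-algebra, and $U$ a quadratic space over $K_v$ with $\dim_{F_v}U=4$. Let $\sW(U)$ be the space of functions $\phi(x,u)$ on $U\times F_v^\times$ which are Schwartz in $x$ and satisfy $\phi(ax,a^{-2}u)=\phi(x,u)$ for $a\in F_v^\times$. The group $SL_2(K_v)$ acts on $\phi(\cdot,u)$ by the Weil representation for $\psi(u\,{\rm tr}(\cdot))$. A similitude $h$ of $U$ with multiplier in $F_v^\times$, and an element $a\in F_v^\times$, act by
\begin{equation}\label{weil}
h\phi(x,u)=\phi(h^{-1}x,\nu(h)u),\qquad{\rm diag}(a,1)\phi(x,u)=\chi(a)|a|\,\phi(x,au).
\end{equation}
Up to an isomorphism compatible with the Heisenberg group, this depends only on the symplectic space $U\otimes K_v^2$ with the action of the two groups. Indeed, a change of basis of $K_v^2$ is composed of an element of $SL_2(K_v)$ and a rescaling of the first basis vector. The latter leaves \eqref{weil} unchanged, and the perfect group $SL_2(K_v)$ can act in only one way.

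For finite $v$ we have $M_v=U_v\otimes F_v^2$, where $U_v$ is a quadratic space with even Clifford algebra $B'_v$. Put $\sW_v=\sW(U_v)$. Since $\chi^2=\eta$, this is a representation of $G(F_v)$. The restricted product $\sW_f$ depends only on $B'\otimes\A_f$ and $\chi$, because rescaling the form only shifts the variable $u$. The map
$$(\tau\phi)(x,u)=\tau\bigl(\phi(x,u_\tau^{-1}u)\bigr)$$
intertwines the representations $\sW_f$ for $\chi$ and for $\tau\chi$. For real $\sigma$, let $\sW_\sigma$ be induced from the Weil representation of $G^0(F_\sigma)$ on even Schwartz functions on $\mathbb H$. Put $\sW=\sW_\infty\otimes\sW_f$.

For $\Phi\in\sW$, the component $\Phi(\cdot,1)$ lies in the Schr\"odinger representation of the Heisenberg group of $M\otimes\A$. This has a unique $M$-invariant functional up to a scalar. We fix one, independently of $\chi$, and denote its value by $\theta(\Phi)$.

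A second model of $\sW$ comes from tori. Call $T'=K'^\times/F'^\times$ \emph{admissible} if $K'=F'[\alpha']\subset B'$, where $\alpha'$ has trace zero and $d'=\alpha'^2\in F'^\times$ is positive at the real places where $B'$ splits. Put
$$J=\cores(\alpha'),\quad d=J^2=N_{F'/F}d',\quad K=F[J],\quad\tK=\cores(K').$$
By Definition \ref{datum}, $d$ is positive exactly on $\delta(B)$, so $K$ is a field which splits $B$. The commuting actions of $\tK$ and $B\otimes K=M_2(K)$ give $M=\tK\otimes_KK^2$, where $\tK$ carries a multiple of the norm form of $\tK/K$. The torus $T'$ is isogenous to the norm one torus $\tK^1$. Comparing characters, we find for the quadratic character $\tilde\eta$ of $\tK/K$ that
\begin{equation}\label{induced}
{\rm Ind}_K^F\,\tilde\eta={\rm Ind}_{F'}^F\,\eta_{K'}.
\end{equation}
In particular $\tK$ is a field, and taking determinants gives $\tilde\eta|_{\A^\times}=\eta$. Let $\sG\supset G_B$ be the group of elements of $GL_2(K)$ with determinant in $F$, modulo $F^\times$.

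\begin{lemma}\label{binary}
For admissible $T'$ there is an isomorphism $\sW\cong\sW(\tK\otimes\A)$ of representations of $(T'\times G_B)(\A)$, under which $\theta(\Phi)=\sum_{x\in\tK}\Phi(x,1)$. The resulting action of $\sG(\A_f)$ on $\sW_f$ is compatible with $\tau$. Moreover, $\theta$ is invariant under $G^0(F)$.
\end{lemma}

\begin{proof}
For finite $v$, the operator $J$ makes $U_v$ a binary quadratic space over $K_v$, and $M_v=U_v\otimes_{K_v}K_v^2$. So $\sW_v$ is itself the binary model, for a different basis of $K_v^2$. For real $\sigma$, the group $(T'\times G_B)(F_\sigma)$ has two components. Both representations are induced from the identity component, on which both are given by the action of $\mathfrak{sp}(M_\sigma)$. This proves the first two assertions.

The sum over $\tK$ is invariant under $(T'\times G_B)(F)\cap G^0(F)$. These subgroups generate $G^0(F)$ as $T'$ varies. Indeed, $G_{B'}(F)^+$ is dense in a connected Lie group, so it is generated by its intersection with any non-empty open set. Take the set of elements which are non-trivial in each factor and hyperbolic at each split place.
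\end{proof}

We now define the kernel. Let $m'$ be the pull-back of $m$ to $F'$. For each $\sigma$, three commuting copies $\fb_1,\fb_2,\fb_3$ of $\mathfrak{sl}_2$ act on $M\otimes_{F,\sigma}\C=\C^2\otimes\C^2\otimes\C^2$. A product $x_1x_2x_3$ with $x_r\in\fb_r$ lies in $\mathfrak{sp}_8$. Let $D$ be the equivariant linear map from $V_{m'}\otimes V_m$ to the enveloping algebra of $\mathfrak{sp}_F(M)\otimes\C$ given at each $\sigma$ by
$$D(e_1^j\otimes e_2^j\otimes e_3^j)=(e_1e_2e_3)^j.$$
For $z\in\fH^n$ let $\phi_z(x)=\exp(2\pi i\sum z_\sigma x_\sigma\bar x_\sigma)$ be the Gaussian on $\mathbb H^n$. The vector valued form $\phi_z\,dz$, where $dz=\bigwedge dz_\sigma$, is equivariant under $G(F_\infty)^+$. For $\phi\in\sW_f$ define a holomorphic $n$-form with values in $V_{m'}\otimes V_m$ by
$$(\widetilde\Theta_\phi(z,g),v)=\theta\bigl(D(v)\phi_z\otimes g\phi\bigr)\,dz.$$
By Lemma \ref{binary} it descends to $\widetilde Y=G^0(F)\backslash\fH^n\times G(\A_f)$.

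This form takes values in the last step of the Hodge filtration. To see this, let $\fb_1$ be the split factor. The element $e_1e_2e_3$ acts as a multiple of $y^2$, where $y=y_1\otimes y_2\otimes y_3$ acts through the Heisenberg algebra. The two Hodge components of $y$ commute, and one of them kills $\phi_z$. Hence
\begin{equation}\label{top}
(e_1e_2e_3)^j\phi_z\ \text{ depends on }e_1\text{ only through the factor }(e_1,n_z)^j.
\end{equation}

The fibres of $\widetilde Y\to Y$ are torsors under $F^\times_+/F^{\times2}$. Let $\Theta_\phi$ be the sum of $\widetilde\Theta_\phi$ over the fibres. The sum is finite, since $\phi$ has compact support in $u$ modulo squares.

We use the local Shimizu correspondence in the following form \cite[\S2.2]{YZZ}. Let $U$ be a quaternion algebra over $F_v$, $\chi=1$, and $\pi_v$ generic. Then $\sW(U)$ has an irreducible quotient with last factor $\pi_v$ if and only if $\pi_v$ has a transfer $\pi_v^U$, and that quotient is $\pi_v^U\otimes\pi_v^U\otimes\pi_v$.

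Let $\pi'$ be the base change of $\pi\otimes\chi$ to $F'$. It has trivial central character, and it is cuspidal because $F'$ is totally real. Apply the Shimizu correspondence at the places split in $F'$, and then strong multiplicity one \cite{Ra}. It follows that projection to the $\pi$-part for $G_B$ gives a $G(\A_f)$-equivariant map
$$\Theta_\sD(\pi):\sW_f\to S_{B'}(\pi')\otimes S_B(\pi).$$

For a split datum, $U_v=B_{1,v}$ with the action $g_1x\bar g_2$. Interchanging $B_1$ and $B_2$ replaces $\phi$ by $\check\phi(x,u)=\phi(\bar x,u)$. We use the same $M$ and $\theta$ for both orderings.

\begin{lemma}\label{swap}
Let $\sD$ be split and $\bh:\sW_f\to\Pi_{B_1}\otimes\Pi_{B_1}\otimes\Pi_B$ an equivariant map. Then $\bh(\check\phi)$ is $\bh(\phi)$ with the first two factors interchanged.
\end{lemma}

\begin{proof}
As $\Pi_B$ is irreducible, it suffices to check this after applying a Whittaker functional on $\Pi_B$. The map then factors through restriction to the set $\{ux\bar x=1\}/\A_f^\times=G_{B_1}(\A_f)$. So it is a multiple of the natural map $C_c^\infty(G_{B_1}(\A_f))\to\Pi_{B_1}\otimes\Pi_{B_1}^\vee$. The involution becomes $g\mapsto g^{-1}$, which corresponds to transposition. Finally, the invariant bilinear form on $\Pi_{B_1}$ is symmetric, because $\Pi_{B_1}$ is unitary and defined over $\R$.
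\end{proof}

\section{Conjugation of the theta kernel}\label{derham}

\begin{proposition}\label{dRprop}
There are constants $\zeta_\sD(\tau)\in\C^\times$, independent of $m$ and $\phi$, such that $\tau_\dR\Theta_\phi=\zeta_\sD(\tau)\,\Theta_{\tau\phi}$. The right side is formed with $\tau\sD$ and $\tau m$.
\end{proposition}

\begin{proof}
{\bf Step 1}: Moduli. Consider quadruples $(A,\lambda,\fb,\varrho)$ of the following kind.
\begin{itemize}
\item $A$ is a complex abelian variety up to isogeny with an action of $F$, and $\lambda$ is an $F$-linear polarization.
\item $\fb\subset\mathfrak{sp}_F(H_1(A,\Q))$ is a Lie subalgebra and a sub-Hodge structure. It is a Lie algebra over $F'\times F$, which acts by endomorphisms of Hodge structure. Its Hodge structure is non-trivial exactly at the real places split in $B'\times B$.
\item $\varrho:M\otimes\hat\Z\to H_1(A,\Q)\otimes\hat\Z$ is an $\A_f$-linear isomorphism, given up to $\A_f^\times$, which carries ${\rm Lie}\,G$ onto $\fb$ linearly over $F'\times F$.
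\end{itemize}
The polarization shows that $\fb$ is compact exactly where its Hodge structure is trivial. By the Hasse principle, $(\fb,H_1(A,\Q))\cong({\rm Lie}\,G,M)$. Since $\nu:B'^\times\times B^\times\to F^\times$ is onto, we can choose this isomorphism to respect the symplectic forms, and it is then unique up to $G^0(F)$ and sign. The complex structure is a point of $\fH^n$, and $\varrho$ is an element of $G(\A_f)$. So $\widetilde Y$ is the set of isomorphism classes of quadruples. The set $Y$ is obtained by taking $\lambda$ up to $F_+^\times$.

Hodge cycles on abelian varieties are absolute \cite{De2}. Therefore $\tau$ maps quadruples for $\sD$ bijectively and $G(\A_f)$-equivariantly to quadruples for $\tau\sD$. Each component of $\widetilde Y$ at finite level is covered by a projective variety carrying a family of quadruples. In the conjugate family $\fb$ is still horizontal, so the classifying map is holomorphic, hence algebraic. We obtain an isomorphism $\tau\widetilde Y_\sD\cong\widetilde Y_{\tau\sD}$, compatible with the de Rham realizations of $\fb$. By Lemma \ref{unique} it covers the isomorphism which defines $\tau_\dR$.

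{\bf Step 2}: Algebraic theta functions. Represent $(A,\lambda)$ by an abelian variety with a symmetric ample line bundle $\sL$. By Mumford's theory \cite[\S\S3--5]{Mu2}, the Heisenberg group of the rational Tate module acts irreducibly on $\varinjlim_NH^0(A,N^*\sL)$, by a purely algebraic construction.

The torsor of connections on $\sL$ is the universal vector extension $A^\natural$, whose Lie algebra is $H_1^\dR(A)$. The pull-back of $\sL$ to $A^\natural$ has a tautological algebraic connection $\nabla$. On the maximal compact subgroup of $A^\natural(\C)$, it is the Chern connection of the metric with invariant curvature. Thus, when sections are written as theta series, the algebraic functionals
$$s\mapsto(\nabla_{y_1}\cdots\nabla_{y_r}s)(0),\qquad y_1,\dots,y_r\in H_1^\dR(A),$$
become $\phi\mapsto\theta(y_1\cdots y_r\,\phi_z\otimes\phi)$, up to one common scalar. An element $x\in\mathfrak{sp}(H_1^\dR(A))$ acts as the symmetric quadratic expression $\hat x$ in the $\nabla_y$ with $[\hat x,\nabla_y]=\nabla_{xy}$. So the operators $D(v)$ are defined algebraically as well.

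{\bf Step 3}: Comparison. Fix a point of $\widetilde Y$ and a representative $\varrho$. The Weil pairing pulls back to $\psi(u\langle\cdot,\cdot\rangle)$ for some $u\in\A_f^\times$. By Step 2, $(\widetilde\Theta_\phi,v)$ at this point is the value of an algebraically defined functional on $\phi(\cdot,u)$, up to a scalar independent of $\phi$, $m$ and $v$. Conjugation replaces $u$ by $uu_\tau$, and $\tau(\phi(\cdot,u))=(\tau\phi)(\cdot,uu_\tau)$. Hence
$$\tau\widetilde\Theta_\phi=\zeta\cdot\widetilde\Theta_{\tau\phi}$$
for a nowhere vanishing function $\zeta$ on $\widetilde Y_{\tau\sD}$, independent of $\phi$ and $m$.

For $m=0$ the forms $\widetilde\Theta_\phi$ have no common zero: in the model of Lemma \ref{binary}, take the characteristic function of a sufficiently small lattice. So $\zeta$ is holomorphic and $G(\A_f)$-invariant. The orbits of $G^0(F)$ in $\fH^n$ are dense, so $\zeta$ is constant. Now sum over the fibres of $\widetilde Y\to Y$.
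\end{proof}

\section{Eisenstein series and the Betti periods of the kernel}\label{betti}

We say that $\sD$ is \emph{suited} to $\pi$ if $\pi'$ transfers to $G_{B'}$, and every finite place at which $\pi$ is square-integrable splits in $F'$.

\begin{theorem}\label{Bthm}
There is a constant $C_\sD\in\C^\times$, depending only on $F',B',B$, with the following property. If $\sD$ is suited to $\pi$ and $L(\half,\pi\otimes\chi)\neq0$, then $\Theta_\sD(\pi)\neq0$. Moreover
$$\Theta_\sD(\pi)\big/\bigl(C_\sD\,L(\half,\pi\otimes\chi)\bigr)$$
is mapped by $\tau^+$ to the same expression for $(\tau\pi,\tau\chi)$.
\end{theorem}

\begin{proof}
Let $T'$ be admissible, to be chosen in Step 4. We use the model of Lemma \ref{binary}. Let $\ell\subset M$ be the Lagrangian $\tK\otimes(K\oplus0)$, and $\ev(\Phi)=\Phi(0,1)$ the corresponding $\ell$-invariant functional. The division algebra $B$ acts on $K^2$, so $B^\times$ is transitive on $\mathbb P^1(K)$. The stabilizer of $\ell$ in $G_B$ is a torus $T=F[\alpha]^\times/F^\times$, where $\alpha^2=d$ and $\alpha$ acts on $\ell$ as $J$.

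{\bf Step 1}: The Siegel--Weil formula. For $\Phi\in\sW$ put
\begin{gather*}
\Theta_\Phi(g)=\sum_{\gamma\in G^0(F)\backslash G(F)}\theta(\gamma g\Phi),\\
f_\Phi(g)=\int_{\A^\times/\A^{\times2}}(g\Phi)(0,u)\,du\qquad(g\in\sG(\A)),
\end{gather*}
where $du$ gives volume one to $\A^\times/F^\times\A^{\times2}$. The multiplier maps $(T'\times G_B)(F)$ onto $F^\times/F^{\times2}$. So on $(T'\times G_B)(\A)$ the function $\Theta_\Phi(g)$ is the sum of $(g\Phi)(x,u)$ over $x\in\tK$ and $u\in F^\times/F^{\times2}$.

The function $f_\Phi$ lies in the principal series $I$ of $\sG(\A)$ induced from
$${\rm diag}(a_1,a_2)\mapsto\chi(a_1a_2)\,\tilde\eta(a_2)\,|a_1/a_2|_K^{1/2}.$$
Let $E(g,f)$ be the value at the centre $s=0$ of the Eisenstein series of $f\in I$. We claim that
\begin{equation}\label{SW}
\int_{[T']}\Theta_\Phi(t,g)\,dt=r\,\vol[T']\,E(g,f_\Phi),\qquad r\in\{\half,1\}.
\end{equation}

By equivariance we may take $g=1$. Average first over $[\tK^1]$. By the Siegel--Weil formula for binary forms \cite[\S2.1]{YZZ}, the term indexed by $u$ becomes half the Eisenstein series on $SL_2(K)$ of the section $g\mapsto(g\Phi)(0,\nu(t)u)$.

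The image of $\nu:[T']\to\A^\times/F^\times\A^{\times2}$ is the kernel of $\eta$. Indeed, in the split case the two factors of $K'$ are different fields. In the twisted case $K'/F$ is not Galois, as its real signature shows, so $F'$ is its only quadratic subfield. For $\eta(u)=-1$ the section $(g\Phi)(0,u)$ is incoherent, and its Eisenstein series vanishes at the centre by the functional equation (cf.\ \cite{Ku}). Integration over $t$ now gives \eqref{SW}.

{\bf Step 2}: Unfolding. Let $\mu$ be the character of $[T]$ by which the sections transform. It is $\tilde\eta\cdot(\chi\circ N_{K/F})$, for one of the two identifications of $F[\alpha]$ with $K$. At the places in $\delta(B)$ it is the sign character. Let $\varphi$ be an automorphic form in the transfer of $\pi$, and $P(\varphi)=\int_{[T]}\mu\varphi$. For a family of sections $f_s$ and large ${\rm Re}\,s$,
$$\int_{[G_B]}E(g,f_s)\varphi(g)\,dg=\int_{T(\A)\backslash G_B(\A)}f_s(g)P(g\varphi)\,dg.$$

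Choose $g_0\in SL_2(K\otimes\A_f)$ carrying the Lagrangians $U_v\otimes(F_v\oplus0)$ to $\ell_v$. Let $\phi_0$ be the value of $\phi_z\,dz$ on unit tangent vectors along the geodesics of $T'\times T$. Define $c\in\C^\times$ by
\begin{equation}\label{defc}
\ev(\phi_0\otimes\phi)=c\cdot(g_0^{-1}\phi)(0,1),
\end{equation}
where the right side is taken in the original model of $\sW_f$. The finite part of $f_\Phi$ is then a constant multiple of $f_\phi(g)=\int(g_0^{-1}g\phi)(0,u)\,du$, and $f_{\tau\phi}=\tau f_\phi$.

Every finite section $f$ is the value at $s=0$ of a Godement section
$$\frac{\chi(\det g)\,|\det g|_K^{1/2+s}}{L(1+2s,\tilde\eta)}\int_{(K\otimes\A_f)^\times}\Psi\bigl((0,t)g\bigr)\,\tilde\eta(t)\,|t|_K^{1+2s}\,dt,$$
with $\Psi$ a Schwartz function and the $L$-factor divided out place by place. Moreover $\tau\Psi$ represents $\tau f$. Identify the row vectors $K^2$ with $B$ by $b\mapsto(0,1)b$. The finite part of the unfolded integral then becomes $L(1+2s,\tilde\eta)^{-1}$ times the Godement--Jacquet operator
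$$\int_{(B\otimes\A_f)^\times}\Psi(b)\,\chi(\nu b)\,|\nu b|^{1+2s}\,\pi(b)\,db=L(\half+2s,\pi\otimes\chi)\,Z_s.$$
On each vector, $Z_s$ is a polynomial in finitely many $Nv^{\pm2s}$ \cite{GJ}. Its coefficients are $\Aut(\C)$-equivariant in $(\Psi,\pi,\chi)$. We write $Z(\phi)$ for $Z_0$ when $\Psi$ represents $f_\phi$.

{\bf Step 3}: The real places. Let $\Delta'$ be the cycle in $X_{B'}$ swept out by $[T']$, with coefficient $v_{\alpha'}$. Let $\Delta$ be the cycle in $X_B$ swept out by $[T]$, with coefficient $\mu\,v_\alpha$. They are compatible with $\tau$. The $\iota_\sigma$ fix $\Delta'$ and act on $\Delta$ by $-1$.

Fix $\sigma$, and write $j=j_\sigma$ and $d=\sigma(d)$. Let $\alpha_r\in\fb_r$ be the components of $(\alpha',\alpha)$, with $\fb_1$ the split factor. Consider the trilinear form
$$\Lambda(x_1,x_2,x_3)=\ev(x_1x_2x_3\,\phi_0)/\ev(\phi_0).$$
It is invariant under the two compact tori. By \eqref{top} it is therefore a multiple of $(x_1,n_z)(x_2,\alpha_2)(x_3,\alpha_3)$. The element $\alpha_1\alpha_2\alpha_3=J\alpha$ acts by $d$ on $\ell$ and by $-d$ on a complement, so $\Lambda(\alpha_1,\alpha_2,\alpha_3)=2d$. The formula for the moments of a Gaussian gives
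$$\ev\bigl((e_1e_2e_3)^j\phi_0\bigr)=(2j-1)!!\,\Lambda(e_1,e_2,e_3)^j\,\ev(\phi_0).$$
With \eqref{zonal} we obtain
\begin{equation}\label{wick}
\ev\bigl(D(v_{\alpha'}\otimes v_\alpha)\phi_0\bigr)=(2j-1)!!\,\kappa_j^2\,(2d)^j\,\ev(\phi_0).
\end{equation}

For $G_B(F_\sigma)$ there is a single line of $T(F_\sigma)^+$-invariant holomorphic forms with values in the last Hodge step. If $\sigma\notin\delta(B)$, it is spanned by $\omega_\sigma=v_\alpha/(v_\alpha,v_\alpha)$. If $\sigma\in\delta(B)$, it is spanned by $\omega_\sigma=(n_z/(n_z,\alpha))^j\,dz/z$, in a coordinate which makes $T$ diagonal.

The remaining archimedean integral pairs two forms. One is $v\mapsto\ev(D(v_{\alpha'}\otimes v)\phi_z)\,dz$, which equals \eqref{wick} times $\omega_\sigma$. The other is the average of $Z(\phi)\bar\omega$ over $[T]$, for $\omega\in S_B(\pi)$, which equals $\int_\Delta Z(\phi)\bar\omega$ times $\bigotimes\bar\omega_\sigma$. The pairing of $\omega_\sigma$ with $\bar\omega_\sigma$ is $\kappa_j^{-1}d^{-j}$ in the first case. In the second case it is, up to a fixed factor,
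$$\frac1\pi\int_0^\pi\Bigl(\frac{2\sin^2x}{d}\Bigr)^jdx=\kappa_j^{-1}d^{-j},$$
and the integral with parameter $s$ converges for ${\rm Re}\,s>-\half$. In both cases the place $\sigma$ contributes $2^jj!$. Altogether,
\begin{equation}\label{main}
\int_{\Delta'\times X_B}(\Theta_\phi,\bar\omega)=C\cdot\prod_\sigma2^{j_\sigma}j_\sigma!\cdot L(\half,\pi\otimes\chi)\int_\Delta Z(\phi)\bar\omega.
\end{equation}
Here $C=C_0\,c\,\vol[T']/L(1,\tilde\eta)$, and $|C_0|$ is independent of $T'$ up to $\Q^\times$. The constant $C$ does not depend on $\pi$, $m$ or $\chi$.

{\bf Step 4}: Choice of the torus. We prescribe $K'$ at the real places as required for admissibility. At a finite place where $\pi'$ is ramified, we let $K'$ split if $B'$ splits. If $B'$ is ramified there, then $\sD$ is split. In that case we take for both factors of $K'_v$ the same field, chosen so that its units fix a vector in the transfer of $\pi_v$.

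We have $L(\half,\pi')=|L(\half,\pi\otimes\chi)|^2\neq0$. By Theorem \ref{waldspurger}, (i) and the product formula for $B'$, the twist $\pi'\otimes\eta_{K'}$ has root number $1$. (For split $\sD$ this applies to each factor.) By Theorem \ref{FH} and \eqref{induced} we can choose $K'$ so that
$$L(\half,\pi_K\otimes\mu)=L(\half,\pi'\otimes\eta_{K'})\neq0.$$
The field $K$ splits at every finite place where $\pi$ is square-integrable. So $P\neq0$ by Theorem \ref{waldspurger}. At a real place the functional is non-zero on the vectors in question: use the Mellin transform in the split case and $v_\alpha$ in the compact case. Hence $\int_\Delta\bar\omega\neq0$ for some $\omega$.

By Steps 2 and 3, the global pairing of finite sections with $\Pi_B$ is thus a product of invariant pairings $I_v\times\pi_v\to\C$. Each is non-zero, as one sees by taking $\Psi_v$ supported near $1\in B_v$. We must show that it is non-zero on the image of $\sW_v$.

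The space $I_v$ is the direct sum of the images of the Weil representations of the binary spaces indexed by $K_v^\times/N\tK_v^\times$. The image of $\sW_v$ consists of the summands in one orbit of $F_v^\times$. It is all of $I_v$ unless $\eta_v=1$ and $\tilde\eta_v\neq1$. In that case there are two orbits, belonging to the two quaternion algebras $U$ over $F_v$.
\begin{itemize}
\item If $B'_v$ is split, then $\pi_v$ is a principal series, by our choice of $K'$. So the pairing vanishes on the part belonging to the division algebra, by the Shimizu correspondence.
\item If $B'_v$ is ramified, then $K_v$ is split and $I_v$ is a tensor product of two principal series of $GL_2(F_v)$. So the invariant pairing is unique up to a scalar \cite{Pr}. The image of $\sW_v$ is its space of $T'(F_v)$-coinvariants, and this has $\pi_v$ as a quotient, by our choice of $K'_v$.
\end{itemize}
In all cases the pairing is non-zero on the image of $\sW_v$. So \eqref{main} does not vanish identically. In particular $\Theta_\sD(\pi)\neq0$, and $\int_{\Delta'}$ is non-zero on $S_{B'}(\pi')$.

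By \eqref{riemann}, both sides of \eqref{main} can be written in terms of the Betti classes $[\Theta_\phi]^+$ and $[\bar\omega]^-$. The last integral is $\Aut(\C)$-equivariant. Now apply $\tau^+$ to $\Theta_\sD(\pi)/(C\,L(\half,\pi\otimes\chi))$, and subtract the same expression for $(\tau\pi,\tau\chi)$, which is defined by Theorem \ref{shimura}. The difference is an equivariant map killed by $\int_{\Delta'}$. Since $S_{B'}(\tau\pi')$ is irreducible, it is zero. This proves the theorem with $C$ in place of $C_\sD$.

{\bf Step 5}: The constant. It remains to show that $C$ is independent of $T'$ up to $\Q^\times$. Take $\tau$ to be complex conjugation. Then $\tau^+=\tau_\dR$, so Step 4 and Proposition \ref{dRprop} give $\bar C/C=\zeta_\sD(\tau)$. It is therefore enough to treat $|C|$.

We have $L(s,\tilde\eta)=L(s,\eta_{K'})$. By the class number formula, $\vol[T']/L(1,\tilde\eta)$ is a fixed constant times a rational multiple of $|N_{F/\Q}d|^{1/2}$. We show that the same holds for $|c|$.

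A Haar measure $dx$ on $\ell_v$ determines, up to a phase, an $\ell_v$-invariant functional by
$$|\ev_{dx}(\phi)|^2=\int_{\ell_v}\langle x\cdot\phi,\phi\rangle\,dx.$$
The isomorphisms between the Schr\"odinger models of rational Lagrangians preserve both the theta functional and the $L^2$-norm. So $|\ev|$ is a fixed multiple of $\prod_v|\ev_{dx_v}|$ whenever $\prod dx_v$ is the Tamagawa measure.

Choose an invertible $\beta\in B$ anticommuting with $\alpha$. The symmetric form $\langle x,\beta x'\rangle$ is non-degenerate on $\ell$. Let $dx_v$ be $|\beta^2|_v^{-1}$ times its self-dual measure. The product of these is the Tamagawa measure. Multiplying $\beta$ by $a\in F_v[\alpha]^\times$ multiplies both $|\beta^2|_v$ and the self-dual measure by $|Na|_v$. So we may compute $dx_v$ with a local choice of $\beta$.

At a real place, the triple $(\alpha_1,\alpha_2,\alpha_3)$ up to positive scalars, together with the base point, is unique up to conjugacy under $G^0(F_\sigma)$. So $|\ev_{dx_\sigma}(\phi_0)|$ is independent of $T'$.

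At a finite place choose $w\in F_v^2$ with $w,\alpha w$ independent. Then
$$\ell_v=\{Jy\otimes w+y\otimes\alpha w:\ y\in U_v\}.$$
Up to a rational factor, the functional $(g_0^{-1}\phi)(0,1)$ in \eqref{defc} belongs to the self-dual measure $dy$ of $U_v$. Take $\beta w=w$ and $\beta\alpha w=-\alpha w$, so that $\beta^2=1$. The symmetric form becomes $-2\det(w,\alpha w)\,(Jy,y')$. Since $J$ has determinant $d^2$ on $U_v$,
$$dx_v=|2\det(w,\alpha w)|_v^2\;|d|_v\;dy.$$
Thus $|c|^2$ is a fixed constant times $|N_{F/\Q}d|$ times the square of a rational number. This completes the proof.
\end{proof}

Call $\epsilon\in\{\pm\}^\Sigma$ \emph{accessible} for $\sD$ if $L(\half,\pi\otimes\chi\xi)\neq0$ for some quadratic character $\xi$ of signature $\epsilon$. By Theorems \ref{waldspurger}, (i) and \ref{FH}, some sign is always accessible. All signs are accessible if $\pi$ is square-integrable at a finite place. They are also all accessible if $\sD$ is twisted, since $\pi\otimes\chi$ is then not self-dual. We read $\epsilon$ as a sign for $Y$.

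\begin{corollary}\label{Bcor}
Assume $\chi^4=1$. There is a constant $C'_\sD$ such that, whenever $\sD$ is suited to $\pi$ and $\epsilon$ is accessible,
$$\Theta_\sD(\pi)=C'_\sD\;p^\epsilon\;\bb_{B'}^\epsilon\otimes\bb_B^\epsilon\otimes\bh^\epsilon.$$
Here $\bh^\epsilon:\sW_f\to\Pi_{B'}\otimes\Pi_B$ is non-zero for each conjugate of $\pi$, and commutes with $\Aut(\C/\Q(i))$.
\end{corollary}

\begin{proof}
Put $(\xi\phi)(x,u)=\xi(u)\phi(x,u)$. Then $\Theta_{\xi\phi}=(\xi\circ\nu)\,\Theta_\phi$. Multiplication by the locally constant function $\xi\circ\nu$ is rational on Betti cohomology. It carries the $\epsilon$-eigenspace for $\pi$ to the $+$-eigenspace for $\pi\otimes\xi$. Since $\tau G(\xi)=\xi(u_\tau)G(\xi)$, the map $\phi\mapsto G(\xi)\,\xi\phi$ commutes with $\tau$. Apply Theorem \ref{Bthm} to $\pi\otimes\xi$. By Theorem \ref{shimura}, $L(\half,\pi\otimes\chi\xi)\sim_{\Q(i)}G(\chi)G(\xi)p^\epsilon$. So $C'_\sD=C_\sD G(\chi)$ has the required property.
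\end{proof}

\section{The Hodge structures and the periods}\label{final}

Twisted data are obtained as follows. Let $q\equiv1\bmod8$ be a prime which is unramified in $F$, such that every finite place where $\pi$ is square-integrable splits in $F'=F(\sqrt q)$. There are infinitely many such primes. Let $\chi$ be a quartic Dirichlet character modulo $q$, composed with the norm. For $R\subset\Sigma$ let $\tilde R$ be the set of places of $F'$ above $R$ at which $\sqrt q>0$. If $R$ is non-empty of even cardinality, there is a twisted datum $\mathcal T(R)$ with $\delta(B')=\tilde R$ and $\delta(B)=\Sigma-R$. It is suited to $\pi$.

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\sD$ be a suited datum for which all signs are accessible. By Corollary \ref{Bcor}, the element $p^\epsilon\,\bb^\epsilon_{B'}\otimes\bb^\epsilon_B$ is independent of $\epsilon$ up to $\sim_{\Q(i)}$. Change the sign at one place $\sigma$, and let $B''$ be the simple factor of $B'\times B$ which is split above $\sigma$. We obtain
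\begin{equation}\label{flip}
t(M_2(F),\sigma,\epsilon)=p^{\epsilon'}/p^\epsilon\sim t(B'',\sigma,\epsilon),
\end{equation}
at first only over $\Q(i)$. Both sides are purely imaginary by Lemma \ref{criterion}, so the relation holds as written.

The right side of \eqref{flip} does not involve the signs at the places where another factor is split. Let $n\geq3$ and $\sigma'\neq\sigma$. Take $\mathcal T(R)$ for a set $R$ of two places which contains $\sigma'$ but not $\sigma$. This shows that $t(M_2(F),\sigma,\epsilon)$ does not depend on $\epsilon_{\sigma'}$, up to $E^\times$. For $n=2$, the same conclusion is Oda's relation $p^{++}p^{--}\sim p^{+-}p^{-+}$, which follows from \eqref{riemann}. So $t(M_2(F),\sigma,\epsilon)\sim t_\sigma$ with $t_\sigma$ independent of $\epsilon$, and Lemma \ref{criterion} gives (i).

For (ii) we may assume $\delta(B)\neq\emptyset$. If $B$ is split at all finite places, it occurs in $\mathcal T(\Sigma-\delta(B))$. Otherwise $\pi$ is square-integrable at a finite place, so all signs are accessible for split data. Choose $\delta_2\subset\Sigma-\delta(B)$ with $|\delta_2|\leq1$ and $|\delta_2|\equiv|\delta(B)|\bmod2$. There is a split datum with $B_1=B$ and $\delta(B_2)=\delta_2$. In both cases \eqref{flip} gives
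\begin{equation}\label{allB}
t(B,\sigma,\epsilon)\sim t_\sigma\qquad(\sigma\in\delta(B)),
\end{equation}
and Lemma \ref{criterion} applies again.
\end{proof}

By \eqref{allB}, Corollary \ref{Bcor} now holds for every $\epsilon$, accessible or not. We use it for $\epsilon=+$, both over $F$ for $\pi$ and over $F'$ for $\pi'$.

Put $k=\Q(i,\sqrt q)$, and let $\tau\in\Aut(\C/k)$ from now on. By Proposition \ref{dRprop}, the maps $\bh^+$ for $\sD$ and $\tau\sD$ are proportional. By Lemma \ref{swap}, so are those for the two orderings of a split datum. Fix one such map $\bh$ in each orbit, and write $\Theta_\sD(\pi)=\vartheta_\sD\otimes\bh$ with $\vartheta_\sD\in\sM_{B'}\otimes\sM_B$. Then
\begin{equation}\label{two}
\tau_\dR\vartheta_\sD=\zeta_\sD(\tau)\,\vartheta_{\tau\sD},\qquad\vartheta_\sD\sim_kC'_\sD\;p^+\;\bb^+_{B'}\otimes\bb^+_B.
\end{equation}
By Lemma \ref{swap}, interchanging $B_1$ and $B_2$ does not change $\vartheta_\sD$, apart from a sign independent of $\pi$ which comes from the order of the differentials. So we regard $\{B_1,B_2\}$ as unordered.

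To combine the relations \eqref{two}, put $\partial\sD=[B']+[B]-\mathbf p$ in the free abelian group on the algebras and two symbols $\mathbf p,\mathbf p'$. For data over $F'$ we use $\mathbf p'$ in place of $\mathbf p$. We set $[B_1\times B_2]=[B_1]+[B_2]$. We also set $[B]=0$ for totally definite $B$, because $\bb_B^+$ is then fixed by $\tau_\dR$.

\begin{lemma}\label{tree}
Assume \eqref{H}, and suppose that $\tau$ acts on $\Sigma$ with order a power of two. Then there is a $\tau$-invariant integral combination $\bt$ of suited data over $F$ and $F'$ with $\partial\bt=\sum_\sigma[B_\sigma]-\mathbf p$.
\end{lemma}

\begin{proof}
First consider a field of even degree, namely $F'$, or $F$ if $n$ is even. For a proper subset $\delta$ of its real places, let $[\delta]$ be the algebra split at $\delta$ whose finite ramification is empty for even $|\delta|$ and $\{v_0\}$ for odd $|\delta|$. Over $F'$ only even sets will occur. Over $F$ put $[\Sigma]=\mathbf p$. A partition into three proper subsets gives a split datum, once an even part is chosen for the role of $B$.

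For $\delta=\delta_1\sqcup\delta_2$ with non-empty parts put
$$a(\delta_1,\delta_2)=(\delta_1,\delta_2,\delta^c)-(\delta,\delta^c,\emptyset),$$
omitting the second term if $\delta=\Sigma$. In each term the last part plays the role of $B$ if it is even, and otherwise the unique even part does. This is symmetric in $\delta_1,\delta_2$ and compatible with $\tau$, and
$$\partial a(\delta_1,\delta_2)=[\delta_1]+[\delta_2]-[\delta].$$

A permutation of $2$-power order of a finite set preserves some unordered binary tree with that set of leaves. This follows by induction. If the permutation is not transitive, split off an orbit. If it is transitive, split the set into the two orbits of its square, choose a tree on one of them, and transport it to the other.

For even $n$, let $\bt$ be the sum of the $a(\delta_1,\delta_2)$ over the nodes of an invariant tree on $\Sigma$.

For odd $n$, there is a fixed place $\sigma_0$, and an invariant partition of $\Sigma-\{\sigma_0\}$ into pairs $R$. Choose an invariant tree whose leaves are the sets $\tilde R$. Summing over its nodes gives a combination $\bt'$ over $F'$ with
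$$\partial\bt'=\sum_R[\tilde R]-\Bigl[\bigcup_R\tilde R\Bigr].$$
For $R=\{\sigma,\sigma'\}$ let $\mathcal S(R)$ be the split datum with $B'=B_\sigma\times B_{\sigma'}$. Then $\partial(\mathcal S(R)-\mathcal T(R))=[B_\sigma]+[B_{\sigma'}]-[\tilde R]$. Hence
$$\bt=\mathcal T(\Sigma-\{\sigma_0\})+\bt'+\sum_R\bigl(\mathcal S(R)-\mathcal T(R)\bigr)$$
has the required properties.
\end{proof}

The constants in \eqref{two} do not depend on the weight. We can therefore determine their effect from a single CM form of weight two.

\begin{lemma}\label{CM}
There is a representation $\pi_0$ with $m=0$, square-integrable at $v_0$ if $n$ is even, for which $\sqrt{d_F}\,p^+\sim\prod_\sigma c_\sigma^+$.
\end{lemma}

\begin{proof}
Choose a CM quadratic extension $K_0/F$, non-split at $v_0$. Choose a Hecke character $\lambda$ of $K_0$ which restricts to $\eta_{K_0}$ on $\A^\times$, is $z/|z|$ at every infinite place, and is non-trivial on the norm one elements at $v_0$. Its automorphic induction $\pi_0$ has $m=0$ and trivial central character, and is supercuspidal at $v_0$. After a quadratic twist, $L(\half,\pi_0)\neq0$.

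The motive of $\pi_0$ is $H^1$ of an abelian variety over $F$. By Faltings' theorem, after enlarging the coefficient field, this variety is isogenous to the Weil restriction of the CM abelian variety attached to $\lambda$. Blasius \cite{Bl} proved Deligne's conjecture for the motives of algebraic Hecke characters of CM fields. Hence $\sqrt{d_F}\,L(\half,\pi_0)\sim\prod c_\sigma^+$, and Theorem \ref{shimura} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Put $r=\sqrt{d_F}\,p^+/\prod_\sigma c_\sigma^+\in(E\otimes\R)^\times$. We show that $r\in E$. Choose $q$ so that it serves for both $\pi$ and $\pi_0$.

Let $\bt$ be any combination with $\partial\bt=\sum[B_\sigma]-\mathbf p$. The corresponding tensor product $\vartheta_\bt$ of powers of the $\vartheta_\sD$ lies in $\bigotimes_\sigma\sM_{B_\sigma}$. By \eqref{two},
$$\vartheta_\bt=C_\bt\,e_\bt\,r\,\bigotimes_\sigma w_\sigma,\qquad\tau_\dR\vartheta_\bt=\zeta_\bt(\tau)\,\vartheta_{\tau\bt},$$
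where $e_\bt\in(E\otimes k)^\times$, and the complex numbers $C_\bt$ and $\zeta_\bt(\tau)$ are independent of $\pi$. The element $\bigotimes w_\sigma$ is fixed by $\tau_\dR$. Hence
$$\tau(r)/r=y_\bt(\tau)\,e_{\tau\bt}/e_\bt,$$
with $y_\bt(\tau)\in\C^\times$ independent of $\pi$. For $\pi_0$ the left side is $1$. Therefore $y_\bt(\tau)\in k$, and $y_\bt(\tau)=1$ if $\tau\bt=\bt$.

It follows that $\tau\mapsto\tau(r)/r$ is a homomorphism $\Aut(\C/k)\to(E\otimes k)^\times$. By Lemma \ref{tree} it is trivial on every $\tau$ which acts on $\Sigma$ with $2$-power order. In particular it has finite image, and $r\in E\otimes kF^{\rm gal}$, where $F^{\rm gal}$ is the Galois closure of $F$.

Since $r$ is real, it lies in the totally real algebra $E\otimes F^{\rm gal}(\sqrt q)$. So the values of the homomorphism are real and have order at most two. Every $\tau$ has an odd power which acts on $\Sigma$ with $2$-power order. Hence the homomorphism is trivial, and $r\in E\otimes\Q(\sqrt q)$. Using two different primes $q$, we conclude that $r\in E$.

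This is (i) for $\epsilon=+$. By \eqref{flip} and \eqref{allB},
$$p^\epsilon/p^+\sim\prod_{\epsilon_\sigma=-}t_\sigma\sim\prod_{\epsilon_\sigma=-}c_\sigma^-/c_\sigma^+,$$
which gives (i) in general. Statement (ii) follows from (i) and Theorem \ref{shimura}.
\end{proof}

\begin{thebibliography}{MSYZ}
\bibitem[Bl]{Bl} D. Blasius, On the critical values of Hecke $L$-series, Ann. of Math. 124 (1986).
\bibitem[Ca]{Ca} H. Carayol, Sur les repr\'esentations $l$-adiques associ\'ees aux formes modulaires de Hilbert, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).
\bibitem[DPV]{DPV} H. Darmon, A. Pozzi, J. Vonk, Diagonal restrictions of $p$-adic Eisenstein families, Math. Ann. 379 (2021).
\bibitem[De1]{De1} P. Deligne, Valeurs de fonctions $L$ et p\'eriodes d'int\'egrales, Proc. Sympos. Pure Math. 33, Part 2 (1979).
\bibitem[De2]{De2} P. Deligne, Hodge cycles on abelian varieties, in Lecture Notes in Math. 900 (1982).
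\bibitem[DN]{DN} K. Doi, H. Naganuma, On the algebraic curves uniformized by arithmetical automorphic functions, Ann. of Math. 86 (1967).
\bibitem[FH]{FH} S. Friedberg, J. Hoffstein, Nonvanishing theorems for automorphic $L$-functions on $GL(2)$, Ann. of Math. 142 (1995).
\bibitem[GJ]{GJ} R. Godement, H. Jacquet, Zeta functions of simple algebras, Lecture Notes in Math. 260 (1972).
\bibitem[GM]{GM} X. Guitart, S. Molina, Periods of modular forms and applications to the conjectures of Oda and of Prasanna--Venkatesh, arXiv:2507.05021.
\bibitem[Ha]{Ha} G. Harder, Eisenstein cohomology of arithmetic groups. The case $GL_2$, Invent. Math. 89 (1987).
\bibitem[Hr]{Hr} M. Harris, $L$-functions of $2\times2$ unitary groups and factorization of periods of Hilbert modular forms, J. Amer. Math. Soc. 6 (1993).
\bibitem[Hi]{Hi} H. Hida, On the critical values of $L$-functions of $GL(2)$ and $GL(2)\times GL(2)$, Duke Math. J. 74 (1994).
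\bibitem[IP1]{IP1} A. Ichino, K. Prasanna, Periods of quaternionic Shimura varieties. I, Contemp. Math. 762 (2021).
\bibitem[IP2]{IP2} A. Ichino, K. Prasanna, Hodge classes and the Jacquet--Langlands correspondence, Forum Math. Pi 11 (2023).
\bibitem[Ku]{Ku} S. Kudla, Central derivatives of Eisenstein series and height pairings, Ann. of Math. 146 (1997).
\bibitem[MS]{MS} Y. Matsushima, G. Shimura, On the cohomology groups attached to certain vector valued differential forms on the product of the upper half planes, Ann. of Math. 78 (1963).
\bibitem[Mi]{Mi} J. S. Milne, Canonical models of (mixed) Shimura varieties and automorphic vector bundles, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.
\bibitem[MSYZ]{MSYZ} S. M\"uller-Stach, M. Sheng, X. Ye, K. Zuo, On the cohomology groups of local systems over Hilbert modular varieties via Higgs bundles, Amer. J. Math. 137 (2015).
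\bibitem[Mu1]{Mu1} D. Mumford, A note of Shimura's paper ``Discontinuous groups and abelian varieties'', Math. Ann. 181 (1969).
\bibitem[Mu2]{Mu2} D. Mumford, with M. Nori and P. Norman, Tata lectures on theta III, Progr. Math. 97 (1991).
\bibitem[Od1]{Od1} T. Oda, Periods of Hilbert modular surfaces, Progr. Math. 19 (1982).
\bibitem[Od2]{Od2} T. Oda, Hodge structures of Shimura varieties attached to the unit groups of quaternion algebras, Adv. Stud. Pure Math. 2 (1983).
\bibitem[Pr]{Pr} D. Prasad, Trilinear forms for representations of $GL(2)$ and local $\epsilon$-factors, Compositio Math. 75 (1990).
\bibitem[RT]{RT} A. Raghuram, N. Tanabe, Notes on the arithmetic of Hilbert modular forms, J. Ramanujan Math. Soc. 26 (2011).
\bibitem[Ra]{Ra} D. Ramakrishnan, A refinement of the strong multiplicity one theorem for $GL(2)$, Invent. Math. 116 (1994).
\bibitem[Sh1]{Sh1} G. Shimura, The special values of the zeta functions associated with Hilbert modular forms, Duke Math. J. 45 (1978).
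\bibitem[Sh2]{Sh2} G. Shimura, On the critical values of certain Dirichlet series and the periods of automorphic forms, Invent. Math. 94 (1988).
\bibitem[Wa1]{Wa1} J.-L. Waldspurger, Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie, Compositio Math. 54 (1985).
\bibitem[Wa2]{Wa2} J.-L. Waldspurger, Correspondances de Shimura et quaternions, Forum Math. 3 (1991).
\bibitem[Yo]{Yo} H. Yoshida, On a conjecture of Shimura concerning periods of Hilbert modular forms, Amer. J. Math. 117 (1995).
\bibitem[YZZ]{YZZ} X. Yuan, S.-W. Zhang, W. Zhang, The Gross--Zagier formula on Shimura curves, Ann. of Math. Studies 184 (2013).
\end{thebibliography}

\end{document}
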